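\documentclass[a4paper,reqno]{amsart}
\usepackage{amssymb,enumitem}
\setlist[enumerate]{wide,label=\textup{(\roman*)}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}\newcommand{\cK}{\mathcal K}\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}\newcommand{\cN}{\mathcal N}\newcommand{\cS}{\mathcal S}
\newcommand{\cX}{\mathcal X}\newcommand{\cY}{\mathcal Y}
\newcommand{\ep}{\varepsilon}\newcommand{\one}{\mathbf 1}\newcommand{\dd}{\mathrm d}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\begin{document}

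\title[Classification of multi-solitons]{Unconditional classification of multi-solitons for the 5D energy-critical wave equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine all the solutions $u$ of the focusing energy-critical wave equation in dimension 5 such that
\[
\lim_{t\to+\infty}\Big\|\nabla_{t,x}\Big(u-v-\sum_{n=1}^NQ_n\Big)(t)\Big\|_{L^2}=0 .
\]
Here the $Q_n$ are Lorentz transforms of non-degenerate stationary states, ground or excited, with arbitrary distinct speeds, and $v$ is zero or a given decaying free wave. These solutions form a single Lipschitz family, whose dimension is the sum of the Morse indices of the states, and any two of them are exponentially close. No rate of convergence is assumed, which answers a question of Martel and Merle. The proof uses the strong Huygens principle in place of the energy method.
\end{abstract}
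\maketitle

\section{Introduction}
\subsection{Main results}
This article concerns the focusing energy-critical wave equation in five space dimensions,
\begin{equation}\label{wave}
\Box u=f(u),\qquad \Box=\partial_t^2-\Delta,\qquad f(u)=|u|^{\frac43}u,\qquad (t,x)\in\R\times\R^5 .
\end{equation}
Let $\cH=\dot H^1\times L^2$. A \emph{solution} on an interval $I$ is a distributional solution with $\vec u=(u,\partial_tu)\in C(I;\cH)$ and $u\in L^{7/3}_{\rm loc}(I;L^{14/3})$. See \cite{KM} for the Cauchy theory.

Let $\Sigma$ be the set of nonzero $q\in\dot H^1$ with $\Delta q+f(q)=0$. It contains the ground state $W=(1+|x|^2/15)^{-3/2}$, as well as sign-changing \emph{excited states} \cite{Ding}. It is invariant under the conformal group, which is generated by translations, dilations, orthogonal maps and the Kelvin transform. Hence the kernel in $\dot H^1$ of
\[
\cL=-\Delta-f'(q)
\]
contains the space $\widetilde{\mathcal Z}_q$ spanned by
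\[
\partial_iq,\qquad \tfrac32q+x\cdot\nabla q,\qquad x_i\partial_jq-x_j\partial_iq,\qquad -3x_iq+|x|^2\partial_iq-2x_i\,x\cdot\nabla q .
\]
The operator $\cL$ has a finite, nonzero number of negative eigenvalues, counted with multiplicity. This number is the \emph{Morse index} of $q$.

For $\ell\in\R^5$ with $|\ell|<1$, set $\gamma=(1-|\ell|^2)^{-1/2}$. The \emph{rest frame} of $\ell$ is
\begin{equation}\label{frame}
s=\gamma(t-\ell\cdot x),\qquad z=x+\frac{\gamma^2}{1+\gamma}(\ell\cdot x)\ell-\gamma\ell t .
\end{equation}
If $q\in\Sigma$, then $q(z)$ is a soliton of \eqref{wave} with speed $\ell$.

Throughout, we fix $N\ge1$, states $q_1,\dots,q_N\in\Sigma$, and pairwise distinct speeds $\ell_1,\dots,\ell_N$ with $|\ell_n|<1$. We write $\gamma_n,s_n,z_n$ for the corresponding quantities, and set
\[
Q_n=q_n(z_n).
\]
Signs, scales and positions are part of the choice of $q_n$. We denote by $-\lambda_{n,j}^2$, $1\le j\le J_n$, with $\lambda_{n,j}>0$, the negative eigenvalues associated with $q_n$, and we put
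\[
J=\sum_{n=1}^NJ_n,\qquad \nu_{n,j}=\lambda_{n,j}\sqrt{1-|\ell_n|^2}.
\]

\begin{definition}
\begin{enumerate}
\item A state $q\in\Sigma$ is \emph{non-degenerate} if the kernel of $\cL$ in $\dot H^1$ is $\widetilde{\mathcal Z}_q$.
\item Let $\frac32<a\le\frac52$. A finite energy solution of $\Box v=0$ is \emph{admissible of order $a$} if, for $T\ge1$,
\[
\|f(v)\|_{L^1((T,\infty);L^2)}+\sum_{n=1}^N\|\jb{x-\ell_nt}^{-3}v\|_{L^2((T,\infty)\times\R^5)}\lesssim T^{-a}.
\]
\end{enumerate}
\end{definition}

\begin{remark}
The ground state is non-degenerate, and there are non-degenerate excited states \cite{MW}. The wave $v=0$ is admissible of order $\frac52$. A free wave with data in $C_c^\infty$ is $O(t^{-2})$ and is supported in a region $||x|-t|\le R$, so it is admissible of order $\frac53$. Admissible waves are therefore dense in the energy space.
\end{remark}

Let $\cM$ be the set of the solutions $u$ of \eqref{wave}, defined for large $t$, such that
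\begin{equation}\label{conv}
\lim_{t\to+\infty}\Big\|\vec u(t)-\vec v(t)-\sum_{n=1}^N\vec Q_n(t)\Big\|_\cH=0 .
\end{equation}
Solutions that coincide for large $t$ are identified. Our main result describes $\cM$.

\begin{theorem}[Classification of multi-solitons]\label{thm1}
Let $q_1,\dots,q_N$ be non-degenerate and let $v$ be admissible of order $a$. There is a bijection $A\mapsto u_A$ from $\R^J$ onto $\cM$ with the following properties.
\begin{enumerate}
\item For every $A$ and for $t$ large,
\[
\Big\|\vec u_A(t)-\vec v(t)-\sum_{n=1}^N\vec Q_n(t)\Big\|_\cH\lesssim_A t^{\frac32-a}.
\]
\item For every bounded set $B\subset\R^J$ there is a time $t_B$ such that all the $u_A$, $A\in B$, are defined on $[t_B,\infty)$. For each $t\ge t_B$, the map $A\in B\mapsto\vec u_A(t)\in\cH$ is bi-Lipschitz.
\item If $A\ne\bar A$, there is a pair $(n,j)$ such that
\[
\lim_{t\to+\infty}\frac1t\log\|\vec u_A(t)-\vec u_{\bar A}(t)\|_\cH=-\nu_{n,j}.
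\]
\end{enumerate}
\end{theorem}

The convergence of the parameters of the solitons need not be assumed, as long as their oscillation is small. For a conformal transformation $\theta$, let $Q_n^\theta=(\theta q_n)(z_n)$ and $\vec Q_n^\theta=(Q_n^\theta,-\ell_n\cdot\nabla Q_n^\theta)$.

\begin{theorem}[Convergence of the parameters]\label{thm2}
Under the same assumptions, there is a neighborhood $\mathcal O$ of the identity in the conformal group with the following property. Let $u$ be a solution such that, for some functions $t\mapsto\theta_n(t)\in\mathcal O$,
\[
\lim_{t\to+\infty}\Big\|\vec u(t)-\vec v(t)-\sum_{n=1}^N\vec Q_n^{\theta_n(t)}(t)\Big\|_\cH=0 .
\]
Then the same holds with transformations $\theta_n^\infty$ independent of $t$. Thus $u$ is one of the solutions given by Theorem \ref{thm1} for the states $\theta_n^\infty q_n$.
\end{theorem}

\begin{remark}
For ground states with collinear speeds and $v=0$, Martel and Merle \cite{MM3} constructed an $N$-parameter family of multi-solitons. They proved that it contains every solution for which the norm in \eqref{conv} is $O(t^{-1/2-\delta})$ for some $\delta>0$, and left the classification under \eqref{conv} alone as an open question. Theorem \ref{thm1} answers it, since (i) gives the rate $t^{-1}$ when $v=0$. The theorem also covers non-collinear speeds, excited states and radiation.
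\end{remark}

\begin{remark}
Chen, Holmer and Shen \cite{CHS} constructed a solution of \eqref{wave} made of a finite energy free wave and one excited state whose shape keeps moving in its conformal class. By Theorem \ref{thm2}, such a motion cannot be of small amplitude when the radiation is admissible, and in particular when there is none.
\end{remark}

\begin{remark}
We do not treat degenerate states. Nor do we treat solutions whose modulation parameters make large excursions, for instance with a scale tending to $0$ or to $\infty$.
\end{remark}

Sums of solitons and a free wave describe bounded global solutions of \eqref{wave} along a sequence of times \cite{DJKM}, so it is natural to ask which solutions have a given asymptotic state. Multi-solitons of \eqref{wave} based on $W$ were constructed in \cite{MM1} for collinear speeds, in \cite{Y1} for speeds that are not too large, and in \cite{MM2} in general. Yuan \cite{Y2} constructed multi-solitons with collinear speeds from non-degenerate excited states that decay like $|x|^{-4}$. See \cite{Kad,Y3} for lower dimensions.

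Much less is known about classification. For one soliton of \eqref{wave}, see \cite{DM,DKM}. Unconditional results for several solitons were obtained by Martel \cite{Ma} and Combet \cite{Co} for generalized KdV equations, and by Chen and Jendrej \cite{CJ} for a Klein--Gordon equation. In those models the solitons decay exponentially. Results that assume a rate of convergence include \cite{CF,MM3}.

The energy functionals of \cite{MM1,MM3,Y2} have a time derivative of relative size $1/t$, and so they cannot create a rate of convergence. Like \cite{CJ}, we use space-time estimates instead. They express the fact that the radiation is prescribed: the error is recovered from its source by the advanced propagator. We split this source into one channel per soliton, as for charge transfer models \cite{RSS,Ch}. The strong Huygens principle and dispersion decouple the channels for any distinct speeds.

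Two difficulties are specific to \eqref{wave}. First, the kernel of $\cL$ lies at the edge of the continuous spectrum, and its elements decay only like $|x|^{-3}$. We modulate each soliton in its own proper time, and we replace the tail of the modulated state by the exact advanced field of a point-like charge. Second, the linear theory controls only the acceleration $\ddot b$ of the parameters, in $L^2$ in time, while the equation contains the terms $\dot b^2$. These are absorbed through the inequality $\|\dot b^2\|_{L^2}\lesssim\|b\|_{L^\infty}\|\ddot b\|_{L^2}$, which requires smallness of $b$ but no decay.

Section \ref{S2} contains the linear theory around one state. In Section \ref{S3} we decompose functions close to the sum of the $N$ solitons, and we prove the linear and nonlinear estimates. Both theorems are proved in Section \ref{S4}.

\subsection{Notation}
We write $(\cdot,\cdot)$ for the scalar product of $L^2(\R^5)$, $\jb z=(1+|z|^2)^{1/2}$, and $g^*$ for the Hardy--Littlewood maximal function of a function $g$ on $\R$. Mixed norms are taken in the variables $(t,x)$, and
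\[
\cS=L^{7/3}_tL^{14/3}_x,\qquad \cX=L^2_tL^5_x\cap\cS .
\]
Thus $\|f(u)\|_{L^1L^2}=\|u\|_\cS^{7/3}$. The change of variables \eqref{frame} preserves $\Box$ and the Lebesgue measure, and
\[
s=t/\gamma-\ell\cdot z,\qquad |x-\ell t|\le|z|\le\gamma|x-\ell t|.
\]
By H\"older's inequality,
\begin{equation}\label{local}
\|\jb z^{-2}\phi\|_{L^2(\R^6)}\lesssim\|\phi\|_{L^2L^5}.
\end{equation}
A dot denotes a derivative in $s$. We write $o(1)$ for a quantity that tends to $0$ as $T\to\infty$, uniformly in the unknowns. Finally, $W_0$ is a fixed smooth radial function equal to $|z|^{-3}$ for $|z|\ge1$, and $\varphi=-\Delta W_0\in C_c^\infty$.

\section{Linear theory for a non-degenerate state}\label{S2}
In this section $q$ is a non-degenerate state, $V=f'(q)$ and $K=\dim\widetilde{\mathcal Z}_q$. We let $(Y_j)$ be an orthonormal family of eigenfunctions for the negative eigenvalues $-\lambda_j^2$ of $\cL$, and $(s,z)$ be the rest frame of some speed $\ell$.

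\subsection{Transforms of stationary solutions}
\begin{lemma}\label{le:family}
There exist functions $Z_k,Z_j'\in C_c^\infty(\R^5)$ and a family $q_b\in\Sigma$, defined for $b\in\R^K$ with $|b|\le b_*$, such that $q_0=q$ and the following holds.
\begin{enumerate}
\item The image of $q$ by any conformal transformation close to the identity is some $q_b$ with $b$ small. The functions $\Psi_k=\partial_{b_k}q_b|_{b=0}$ form a basis of $\widetilde{\mathcal Z}_q$, and
\[
(q_b-q,Z_k)=b_k,\qquad (Y_j,Z_k)=(\Psi_k,Z_j')=0,\qquad (Y_j,Z'_{j'})=\delta_{jj'}.
\]
\item We have $|q|\lesssim\jb z^{-3}$ and
\[
q_b=q+c(b)W_0+\tilde q_b,
\]
where $c\in C^3$, $c(0)=0$, $\tilde q_0=0$, and
\begin{equation}\label{tail}
|\partial_b^\mu\partial_z^{\mu'}\tilde q_b|\lesssim\jb z^{-4-|\mu'|}\qquad\text{for }|\mu|+|\mu'|\le3 .
\end{equation}
\end{enumerate}
\end{lemma}
\begin{proof}
Choose generators $X_1,\dots,X_K$ of the conformal group such that the functions $\Psi_k=X_kq$ form a basis of $\widetilde{\mathcal Z}_q$. Set $q_b=\exp(\sum b_kX_k)q$. The $X_k$ span a complement of the Lie algebra of the stabilizer of $q$, which gives the first claim. The functions $\Psi_k,Y_j$ are linearly independent, so they have a dual family $Z_k,Z_j'$ in $C_c^\infty$. The smooth map $b\mapsto((q_b-q,Z_k))_k$ is tangent to the identity at $0$, and we take it as a new coordinate. This proves (i).

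By stereographic projection, $q$ corresponds to an $H^1$ solution of the Yamabe equation on $\mathbb S^5$. This solution is bounded \cite{Tr}, and it is $C^4$ by Schauder estimates since $f\in C^{2,1/3}_{\rm loc}$. The conformal group acts smoothly on $\mathbb S^5$. Hence $q_b(z)$ is $C^4$ in $(b,z)$, and
\[
q_b(z)=|z|^{-3}\Gamma(b,z/|z|^2)\quad\text{for }|z|\ge1,
\]
with $\Gamma$ of class $C^4$ on $\{|b|\le b_*\}\times\{|\zeta|\le1\}$. Taking $c(b)=\Gamma(b,0)-\Gamma(0,0)$, we get (ii) from the mean value theorem.
\end{proof}

We put $c'=\nabla c(0)$ and $\tilde\Psi_k=\Psi_k-c'_kW_0$, so that $|\tilde\Psi_k|\lesssim\jb z^{-4}$. The letters $Z,\Psi,\tilde\Psi$ without an index denote $\R^K$-valued functions.

\subsection{The advanced propagator}
Let
\[
\cA F(t)=\int_t^\infty\frac{\sin((t'-t)|D|)}{|D|}F(t')\,\dd t',\qquad\text{so that}\quad\Box\cA F=F .
\]
This operator is Lorentz invariant. In dimension 5, with $r=|z-z'|$,
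\begin{equation}\label{kernel}
\cA F(s,z)=\frac1{8\pi^2}\int_{\R^5}\big(r^{-3}F-r^{-2}\partial_sF\big)(s+r,z')\,\dd z'.
\end{equation}
In particular, the value of $\cA F$ at a point depends only on $F$ near the future light cone of that point (strong Huygens principle). We use the Strichartz estimate \cite{KT} and the fixed time estimate \cite{St}:
\begin{gather}
\sup_t\|\nabla_{t,x}\cA F(t)\|_{L^2}+\|\cA F\|_\cX\lesssim\|F\|_{L^1L^2},\label{str}\\
\Big\|\frac{\sin(t|D|)}{|D|}g\Big\|_{L^3}\lesssim|t|^{-\frac23}\|g\|_{L^{3/2}}.\label{disp}
\end{gather}
Free waves of finite energy belong to $\cX$ as well. The proof of (i) below is in the spirit of \cite{SS}.

\begin{lemma}\label{le:free}
\begin{enumerate}
\item The left side of \eqref{str} is also bounded by $C\|\jb z^{3/4}F\|_{L^2(\R^6)}$. In both cases $\|\nabla_{t,x}\cA F(t)\|_{L^2}\to0$ as $t\to+\infty$.
\item Let $z_1,z_2$ be the rest frame variables of two speeds $\ell_1\ne\ell_2$. Then
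\[
\|\jb{z_1}^{-3}\cA h\|_{L^2(t>T)}\le o(1)\,\|\jb{z_2}h\|_{L^2(t>T)} .
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Proof of (i). Suppose first that $F$ is supported in $\{|x-\ell t|\le R\}$, with $R\ge1$. Let $F_i=\one_{[iR,(i+1)R)}(t)F$ for $i\in\mathbb Z$. By the Huygens principle, $\cA F_i$ is supported in
\[
\big\{(t,x):\ \big|\,iR-t-|x-iR\ell|\,\big|\le3R\big\}.
\]
The function $\sigma\mapsto\sigma-|x-\sigma\ell|$ increases at rate at least $1-|\ell|$. So each point belongs to a bounded number of these sets, independently of $R$. Hence $|\cA F|^2\lesssim\sum_i|\cA F_i|^2$, and likewise for $\nabla_{t,x}\cA F$. All the exponents on the left of \eqref{str} are at least $2$. By Minkowski's inequality, that side is bounded by
\[
C\Big(\sum_i\|F_i\|^2_{L^1L^2}\Big)^{\frac12}\le CR^{\frac12}\|F\|_{L^2}.
\]
Summing over dyadic shells in $\jb z$ gives the estimate. Applying it to $\one_{t>T}F$ gives the limit.

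Proof of (ii). Let $R\ge1$. By (i) and \eqref{local}, the part of $h$ in $\{|z_2|>R\}$ and the part of $\cA h$ in $\{|z_1|>R\}$ contribute $O(R^{-1/4})$ to the operator norm. In the remaining term, the times $t$ and $t'$ interact only if
\[
\big|\,t'-t-|\ell_1t-\ell_2t'|\,\big|\le2R .
\]
For fixed $t$, this confines $t'$ to a set of measure $O(R)$, and conversely. It also forces $t'-t\gtrsim T$ when $T\gg R$. By \eqref{disp}, the wave propagator between the two balls has $L^2$ operator norm $O(R^{5/3}T^{-2/3})$. By the Schur test, the remaining term is $O(R^{8/3}T^{-2/3})$. We let $T\to\infty$ and then $R\to\infty$.
\end{proof}

For functions $c,g$ of the variable $s$, define
\begin{align*}
\Phi[c]&=\cA\big(c(s)\varphi(z)\big)=\frac1{8\pi^2}\int\big(r^{-3}c(s+r)-r^{-2}\dot c(s+r)\big)\varphi(z')\,\dd z',\\
\Theta[g]&=-\frac1{8\pi^2}\int r^{-3}\Big(\int_0^r\sigma g(s+\sigma)\,\dd\sigma\Big)\varphi(z')\,\dd z'.
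\end{align*}
Since $(8\pi^2|z|^3)^{-1}*\varphi=W_0$, Taylor's formula gives
\begin{equation}\label{PhiTheta}
\Phi[c]=c(s)W_0(z)+\Theta[\ddot c].
\end{equation}

\begin{lemma}\label{le:charge}
We have
\begin{gather}
\|\jb z^{-2}\Theta[g]\|_{L^2(\R^6)}+\|\Theta[g]\|_\cS\lesssim\|g\|_{L^2},\label{Theta}\\
|\Phi[c]|\lesssim\|c\|_{L^\infty}\jb z^{-3}+\|\dot c\|_{L^\infty}\jb z^{-2},\label{Phi1}\\
\|\nabla_{t,x}\Phi[c](t)\|_{L^2}\lesssim\|c\|_{W^{1,\infty}}+\|\ddot c\|_{L^2}.\label{Phi2}
\end{gather}
In \eqref{Phi1} and \eqref{Phi2}, only the values $c(s+r)$ with $|z'|\le1$, and their derivatives, are involved.
\end{lemma}
\begin{proof}
Let $G=\|g\|_{L^2}$ and $M=g^*(t/\gamma)$. Since $|s-t/\gamma|\le|z|$,
\[
|\Theta[g]|\lesssim\jb z^{-2}\int_0^{|z|+1}|g(s+\sigma)|\,\dd\sigma\lesssim\min\big(M\jb z^{-1},\,G\jb z^{-\frac32}\big).
\]
At time $t$, this gives $\|\jb z^{-2}\Theta[g]\|_{L^2_x}\lesssim M$. Splitting the integral at $|z|=(G/M)^2$, it also gives $\|\Theta[g]\|_{L^{14/3}_x}^{7/3}\lesssim M^2G^{1/3}$. Now \eqref{Theta} follows from the maximal theorem.

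Estimate \eqref{Phi1} is immediate. Next,
\[
|\nabla_{t,x}\Phi[c]|\lesssim\|c\|_{W^{1,\infty}}\jb z^{-3}+\int r^{-2}|\ddot c(s+r)|\,|\varphi(z')|\,\dd z'.
\]
For fixed $t$ and $z'$, write $z=z'+r\omega$ with $|\omega|=1$. Then $s+r=t/\gamma-\ell\cdot z'+r(1-\ell\cdot\omega)$. In these polar coordinates, the $L^2_x$ norm of $r^{-2}\ddot c(s+r)$ is at most $C\|\ddot c\|_{L^2}$. This proves \eqref{Phi2}.
\end{proof}

\subsection{Inversion of the linearized problem}
We will fix the modulation parameters by averaging in time, rather than by an orthogonality condition. This avoids a loss of time derivatives. Set
\[
\cF h(s)=\int_0^\infty(3\sigma-\sigma^2)e^{-\sigma}h(s+\sigma)\,\dd\sigma,\qquad
\cK h(s)=3h(s)-8\int_0^\infty e^{-3\sigma}h(s+\sigma)\,\dd\sigma .
\]
On $e^{ps}$ with $\Re p\le0$, these operators act as multiplication by
\[
\widehat\cF(p)=\frac{1-3p}{(1-p)^3},\qquad\widehat\cK(p)=\frac{1-3p}{3-p}.
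\]
We have $\widehat\cF(0)=1$ and $p^2\widehat\cF=\widehat\cK(1-\widehat\cF)$. Hence, if $h$ is uniformly locally in $L^2$,
\begin{equation}\label{filter}
b=\cF h\quad\Longrightarrow\quad\ddot b=\cK(h-b).
\end{equation}

Let $\mathsf H$ be the space of functions with $\jb z^{-3}\ep\in L^2(\R^5)$, and let $\cY_S=L^2((S,\infty);\mathsf H)$. For $\ep\in\cY_S$, define on $\{s>S\}$
\begin{equation}\label{defB}
m=\cK(\ep,Z),\qquad h=V\ep-m\cdot\tilde\Psi,\qquad\cB\ep=\cA h+\Theta[c'\cdot m].
\end{equation}
All three depend only on the future values of $\ep$. By \eqref{local}, \eqref{Theta} and Lemma \ref{le:free} with $\ell=0$,
\begin{equation}\label{boundB}
\|m\|_{L^2}+\|\jb zh\|_{L^2}+\|\jb z^{-2}\cB\ep\|_{L^2}\lesssim\|\ep\|_{\cY_S}.
\end{equation}
Formally $\cB\ep=\cA(V\ep-m\cdot\Psi)$. So the equation $\ep=\cB\ep$ says that $\ep+b\cdot\Psi$, with $\ddot b=m$, solves the linearized equation without radiation. Define the bounded functionals
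\begin{equation}\label{defalpha}
\alpha_j(\ep;S)=\frac{\lambda_j}{1-e^{-\lambda_j}}\int_S^{S+1}(\ep(s),Z_j')\,\dd s .
\end{equation}

\begin{proposition}\label{pr:model}
The map $\ep\mapsto\big((1-\cB)\ep,(\alpha_j(\ep;S))_j\big)$ is an isomorphism from $\cY_S$ onto the product of $\cY_S$ and a Euclidean space, with bounds independent of $S$. The preimage of $(0,\alpha)$ is $\sum_j\alpha_je^{-\lambda_j(s-S)}Y_j$.
\end{proposition}
\begin{proof}
By translation invariance, we may take $S=0$.

\textbf{Step 1.} The symbol. For $\Re p\le0$, let $R_0(p)$ be the convolution with $(8\pi^2r^3)^{-1}e^{pr}(1-pr)$, and let $\vartheta(p)=e^{-ps}\Theta[e^{ps}]$, which is a function of $z$. By \eqref{kernel}, the operator $\cB$ on $L^2(\R;\mathsf H)$ is the multiplier in $s$ with symbol
\begin{equation}\label{symbol}
\widehat\cB(p)\ep=R_0(p)(V\ep-m\cdot\tilde\Psi)+(c'\cdot m)\vartheta(p),\qquad m=\widehat\cK(p)(\ep,Z).
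\end{equation}
For $\Re p<0$ we have $R_0(p)=(p^2-\Delta)^{-1}$, and \eqref{PhiTheta} gives
\[
p^2\vartheta(p)=R_0(p)\varphi-W_0=-p^2R_0(p)W_0 .
\]
Let $\Pi\ep=(\ep,Z)\cdot\Psi$, which is a bounded projection on $\mathsf H$. Then
\begin{equation}\label{symbol2}
\widehat\cB(p)=R_0(p)\big(V-\widehat\cK(p)\Pi\big).
\end{equation}
By dominated convergence as $p\uparrow0$ along the real axis, \eqref{symbol2} also holds at $p=0$.

\textbf{Step 2.} Nonzero frequencies. Let $\Re p<0$. Since $V\Psi=-\Delta\Psi$, we have $(1-R_0(p)V)\Psi=p^2R_0(p)\Psi$. Therefore
\[
1-\widehat\cB(p)=(1-R_0(p)V)\big(1+p^{-2}\widehat\cK(p)\Pi\big).
\]
If $p$ is not one of the $-\lambda_j$, both factors are invertible on $\mathsf H$, and
\begin{equation}\label{inverse}
\mathsf M(p):=(1-\widehat\cB(p))^{-1}=\big(1-\widehat\cF(p)\Pi\big)\big(1+(p^2+\cL)^{-1}V\big).
\end{equation}
Since $|V|\lesssim\jb z^{-4}$, the operator $\cL$ has no positive eigenvalue \cite{Ka}, and the limiting absorption principle holds \cite{Ag}. That is, $\jb z^{-1}(p^2+\cL)^{-1}\jb z^{-1}$ is bounded on $L^2$, uniformly for $\Re p<0$ outside any neighborhood of $0$ and of the $-\lambda_j$. As $V$ maps $\mathsf H$ into $\jb z^{-1}L^2$, the same uniform bound holds for $\mathsf M(p)$ on $\mathsf H$. The poles $-\lambda_j$ of $\mathsf M$ are simple. Since $\Pi Y_j=0$, the range of each residue lies in the corresponding eigenspace of $\cL$.

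\textbf{Step 3.} Zero frequency. The kernel of $R_0(p)-R_0(0)$ is $O(|p|r^{-2})$. Convolution with $r^{-2}$ maps $L^{3/2}\supset\jb z^{-1}L^2$ into $L^{15}\subset\mathsf H$. Moreover, $|\vartheta(p)|\lesssim\jb z^{-1}$, and $\vartheta(p)$ is pointwise continuous in $p$. By \eqref{symbol}, $\widehat\cB(p)\to\widehat\cB(0)$ in operator norm as $p\to0$.

By Hardy's inequality, $R_0(0)$ maps $\jb z^{-1}L^2$ into $\dot H^1$, which embeds compactly in $\mathsf H$. So $\widehat\cB(0)$ is compact. Suppose that $\ep=\widehat\cB(0)\ep$, that is,
\[
\ep=R_0(0)(V\ep-m\cdot\Psi),\qquad m=\tfrac13(\ep,Z).
\]
Pair this identity with $V\Psi_k$ and use $R_0(0)V\Psi_k=\Psi_k$. Fubini's theorem applies because $R_0(0)|V\Psi_k|\lesssim\jb z^{-3}\in L^2$. We obtain $(m\cdot\Psi,\Psi_k)=0$ for all $k$, so $m=0$. Then $\ep=R_0(0)V\ep$ lies in $\dot H^1$ and $\cL\ep=0$. By non-degeneracy and $(\ep,Z)=0$, we get $\ep=0$. Hence $1-\widehat\cB(0)$ is invertible, and $\mathsf M(p)$ is bounded near $p=0$.

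\textbf{Step 4.} Conclusion. We have shown that
\[
\mathsf M(p)=\mathsf M_0(p)+\sum_\lambda\frac{\mathsf M_\lambda}{p+\lambda},
\]
where $\lambda$ runs over the distinct $\lambda_j$, and $\mathsf M_0$ is bounded and analytic in $\Re p<0$. The boundary values of $\mathsf M$ define a bounded inverse of $1-\cB$ on $L^2(\R;\mathsf H)$. Extending a function of $\cY_0$ by zero, applying this inverse and restricting to $s>0$, we obtain a bounded right inverse of $1-\cB$ on $\cY_0$.

Now let $\ep\in\cY_0$ satisfy $\ep=\cB\ep$ on $s>0$, and extend it by zero. Then $g=(1-\cB)\ep$ is supported in $s\le0$. By the Paley--Wiener theorem, the multiplier $\mathsf M_0$ preserves this support property. So, for $s>0$,
\[
\ep(s)=\sum_\lambda\mathsf M_\lambda\int_{-\infty}^0e^{-\lambda(s-s')}g(s')\,\dd s'\in\operatorname{Span}\big(e^{-\lambda_js}Y_j\big).
\]
Conversely, $\widehat\cB(-\lambda_j)Y_j=Y_j$ by \eqref{symbol2}. The functionals \eqref{defalpha} are dual to the basis $(e^{-\lambda_js}Y_j)$ of the kernel, and the proposition follows.
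\end{proof}

\section{Decomposition around the sum of $N$ solitons}\label{S3}
An index $n$ refers to the objects of Section \ref{S2} for the state $q_n$, in the rest frame of $\ell_n$. We often omit it.

\subsection{Time function and norms}
We need a time function that agrees near each soliton with a multiple of its proper time. Let $\delta>0$ be small. Since $\dd r/r$ is not integrable at $0$, there are $\delta'>0$ and a smooth $\psi:[0,\infty)\to[0,1]$ such that
\[
\psi=1\text{ on }[0,2\delta'],\qquad\psi=0\text{ on }[\delta,\infty),\qquad|r\psi'(r)|\le\delta .
\]
For $t>0$, set
\[
\tau=t+\sum_n\psi(|z_n|/t)(\gamma_ns_n-t),\qquad D_T=\{\tau>T\}.
\]
For $\delta$ small, the terms of the sum have disjoint supports. Since $\gamma_ns_n-t=-\gamma_n\ell_n\cdot z_n$, we have $|\tau-t|\le C_0\delta t\le t/2$, where $C_0$ depends only on the speeds. Up to an error $O(\delta)$, the differential $\dd\tau$ is at each point a convex combination of $\dd t$ and of one of the $\gamma_n\dd s_n$. Thus $\tau$ increases along future causal curves, and \emph{$D_T$ contains the future cone of each of its points}. In particular, $\cA$ acts on functions defined on $D_T$. Moreover,
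\[
\{t>T^+\}\subset D_T\subset\{t>T/2\},\qquad T^+=T/(1-C_0\delta).
\]
From now on $T$ is large, and constants other than $C_0$ may depend on $\delta$.

Let $\chi_n=\chi(|z_n|/t)$, where $\chi$ is smooth, equal to $1$ on $[0,\delta']$, and supported in $[0,2\delta']$. Set
\[
\Omega_n=\{|z_n|\le\delta't\},\qquad\Omega_0=\Big(\bigcup_{n=1}^N\Omega_n\Big)^c,\qquad I_n=(T/\gamma_n,\infty).
\]
On the support of $\chi_n$ we have $\tau=\gamma_ns_n$, so there the condition $\tau>T$ is equivalent to $s_n\in I_n$. Outside $\Omega_n$ we have $|z_n|\gtrsim T$, both in $D_T$ and in $\{s_n\in I_n\}$.

We denote by $\cS_T,\cX_T$ the norms $\cS,\cX$ restricted to $D_T$, and we set
\begin{gather*}
\|g\|_{\cY_{n,T}}=\|\jb{z_n}^{-3}g\|_{L^2(\Omega_n\cap D_T)},\\
\|F\|_{\cN_T}=\inf_{F=F_0+\dots+F_N}\Big(\|F_0\|_{L^1L^2(D_T)}+\sum_{n=1}^N\|\jb{z_n}^{\frac34}F_n\|_{L^2(D_T)}\Big).
\end{gather*}
By \eqref{str} and Lemma \ref{le:free},
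\begin{equation}\label{AN}
\|\cA F\|_{\cX_T}+\sup_{t>T^+}\|\nabla_{t,x}\cA F(t)\|_{L^2}\lesssim\|F\|_{\cN_T}.
\end{equation}
We also have the following uniqueness property:
\begin{equation}\label{duhamel}
\Box\phi\in\cN_T\ \text{ and }\ \lim_{t\to+\infty}\|\vec\phi(t)\|_\cH=0\quad\Longrightarrow\quad\phi=\cA\Box\phi\ \text{ on }D_T .
\end{equation}
Indeed, $\phi-\cA\Box\phi$ is a free wave. It vanishes for $t>T^+$ by conservation of energy, and then on $D_T$ by finite speed of propagation.

The unknowns will be $\xi=(\rho,(m_n))$, and the data $(F,g)=(F,(g_n))$. Their norms are
\[
\|\xi\|_T=\|\rho\|_{\cX_T}+\sum_n\|m_n\|_{L^2(I_n)},\qquad\|(F,g)\|_T=\|F\|_{\cN_T}+\sum_n\|g_n\|_{\cY_{n,T}} .
\]
For both, we define
\[
\tn\cdot_T=\sup_{l\in\mathbb N}\,(1+l/T)^a\|\cdot\|_{T+l},\qquad\text{so that}\quad\tn\cdot_{T+l}\le(1+l/T)^{-a}\tn\cdot_T .
\]
We will often use an elementary fact. If $0<\theta<1$, $\sigma\ge0$, $T\ge1$, and nonnegative sequences satisfy $x_{l+1}\le\theta x_l+y_l$, then
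\begin{equation}\label{discrete}
\sup_l\,(1+l/T)^\sigma x_l\lesssim_{\theta,\sigma}x_0+\sup_l\,(1+l/T)^\sigma y_l .
\end{equation}

\subsection{The decomposition}
Consider functions $b_n:I_n\to\R^{K_n}$ of the variable $s_n$, with $\ddot b_n\in L^2(I_n)$ and
\[
\beta_0(T):=\max_n\sup_{I_n}|b_n|\le b_*,\qquad\beta_1(T):=\max_n\sup_{I_n}|\dot b_n|\le1 .
\]
Extend $\ddot b$ by zero. By Taylor's formula, $|\dot b(s)|\lesssim\beta_0/L+L\,\ddot b^*(s)$ for every $L>0$. Optimizing in $L$, as in \cite{MS}, we get $|\dot b|^2\lesssim\beta_0\ddot b^*$, and so
\begin{equation}\label{GN}
\big\||\dot b_n|^2\big\|_{L^2(I_n)}\lesssim\beta_0\|\ddot b_n\|_{L^2(I_n)} .
\end{equation}

We define the modulated soliton by
\[
P_n=P_n[b]=Q_n+\chi_n\tilde q_{n,b_n}+\Phi_n[c_n(b_n)].
\]
This is well defined on $D_T$. Indeed, the future cone of a point of $D_T$ meets $\{|z_n|\le1\}$ inside $\Omega_n\cap D_T$, where $s_n\in I_n$.

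\begin{lemma}\label{le:P}
The following holds on $D_T$.
\begin{enumerate}
\item We have $|P_n|\lesssim\jb{z_n}^{-3}+\beta_1\jb{z_n}^{-2}$, and
\begin{gather}
P_n=q_{n,b_n}+\Theta_n[\partial_s^2c_n(b_n)]\quad\text{on }\Omega_n,\label{Pnear}\\
\Box P_n=(1-\chi_n)f(Q_n)+\chi_nf(q_{n,b_n})+\chi_n\partial_s^2\tilde q_{n,b_n}+[\Box,\chi_n]\tilde q_{n,b_n}.\label{BoxP}
\end{gather}
\item For two such functions $b,\bar b$, and for $t>T^+$,
\begin{equation}\label{Pen}
\|\vec P_n[b](t)-\vec P_n[\bar b](t)\|_\cH\lesssim\|b_n-\bar b_n\|_{W^{1,\infty}(I_n)}+\|\partial_s^2(c_n(b_n)-c_n(\bar b_n))\|_{L^2(I_n)}.
\end{equation}
If $\bar b$ is constant, then $P_n[\bar b]-q_{n,\bar b_n}(z_n)$ has energy norm $O(t^{-5/2})$ at time $t$.
\end{enumerate}
\end{lemma}
\begin{proof}
The pointwise bound follows from \eqref{Phi1}, and \eqref{Pnear} follows from \eqref{PhiTheta}. For \eqref{BoxP}, we use
\[
-\Delta\tilde q_b=f(q_b)-f(q)-c(b)\varphi,\qquad\Box\Phi[c]=c\varphi,\qquad\chi_n\varphi=\varphi .
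\]
Estimate \eqref{Pen} follows from \eqref{tail} and \eqref{Phi2}. For constant $\bar b$, the difference equals $-(1-\chi_n)\tilde q_{\bar b}$, and we use \eqref{tail} again.
\end{proof}

We look for solutions of the form
\begin{equation}\label{ansatz}
u=v+\sum_nP_n+\rho,\qquad\text{and we set}\quad\ep_n=\one_{\Omega_n}(u-q_{n,b_n}),\quad m_n=\ddot b_n .
\end{equation}
Define
\begin{align}
g_n&=v+\sum_{n'\ne n}P_{n'}+\Theta_n\big[\partial_s^2c_n(b_n)-c_n'\cdot m_n\big]\quad\text{on }\Omega_n,\label{defg}\\
F&=\sum_n\one_{\Omega_n}(F_{n,1}-F_{n,2})+\one_{\Omega_0}f(u)-\sum_n\one_{\Omega_n^c}\Box P_n,\label{defF}
\end{align}
where
\[
F_{n,1}=f(q_{n,b_n}+\ep_n)-f(q_{n,b_n})-V_n\ep_n,\qquad F_{n,2}=\partial_s^2\tilde q_{n,b_n}-m_n\cdot\tilde\Psi_n .
\]
By \eqref{Pnear} and \eqref{BoxP},
\begin{gather*}
\ep_n=\one_{\Omega_n}(\rho+\Theta_n[c'_n\cdot m_n]+g_n),\\
\Box u-f(u)=\Box\rho-F-\sum_n\one_{\Omega_n}(V_n\ep_n-m_n\cdot\tilde\Psi_n).
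\end{gather*}
This leads us to the following system on $D_T$:
\begin{equation}\label{L}
\left\{\begin{aligned}
\ep_n&=\one_{\Omega_n}\big(\rho+\Theta_n[c_n'\cdot m_n]+g_n\big),\\
m_n&=\cK(\ep_n,Z_n),\\
\rho&=\cA\Big(F+\sum_n\one_{\Omega_n}(V_n\ep_n-m_n\cdot\tilde\Psi_n)\Big).
\end{aligned}\right.
\end{equation}
We say that $(\rho,b)$ solves the \emph{modulated system} on $D_T$ if $\xi=(\rho,\ddot b)$ has finite norm and solves \eqref{L}, with $g$ and $F$ given by \eqref{defg} and \eqref{defF}. Then $\Box u=f(u)$ on $D_T$. By \eqref{AN} and Lemma \ref{le:P}, $u$ has bounded energy norm for $t>T^+$, and its $\cS$ norm on unit time intervals is bounded. So $u$ is a solution of \eqref{wave} on $(T^+,\infty)$.

Both \eqref{L} and the modulated system are preserved by restriction to $D_{T'}$ for $T'>T$.

\subsection{Linear estimates}
We first regard $(F,g)$ as given. We view $\ep_n$ as an element of $\cY_{T/\gamma_n}$ vanishing outside $\Omega_n$, and we set
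\[
\alpha(T)=\big(\alpha_j(\ep_n;T/\gamma_n)\big)_{n,j}\in\R^J,\qquad\mathrm E=\operatorname{diag}(e^{-\nu_{n,j}}).
\]

\begin{proposition}\label{pr:lin}
Let $T$ be large, $\|(F,g)\|_T<\infty$ and $\alpha\in\R^J$. Then \eqref{L} has a unique solution with $\|\xi\|_T<\infty$ and $\alpha(T)=\alpha$. With constants independent of $T$,
\begin{gather}
\|\xi\|_T+\sup_{t>T^+}\|\vec\rho(t)\|_\cH\lesssim|\alpha|+\|(F,g)\|_T,\label{lin1}\\
|\alpha(T+1)-\mathrm E\alpha|\le C\|(F,g)\|_T+o(1)|\alpha|,\label{lin2}\\
\tn\xi_T\lesssim|\alpha|+\tn{(F,g)}_T.\label{lin3}
\end{gather}
\end{proposition}
\begin{proof}
Define $m_n$ and $h_n$ from $\ep_n$ by \eqref{defB}. After elimination of $\rho$, the system \eqref{L} is equivalent to the following equations in the spaces $\cY_{T/\gamma_n}$:
\begin{align*}
(1-\cB_n)\ep_n={}&-\one_{\Omega_n^c}\cB_n\ep_n-\one_{\Omega_n}\cA(\one_{\Omega_n^c}h_n)+\one_{\Omega_n}\sum_{n'\ne n}\cA(\one_{\Omega_{n'}}h_{n'})\\
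&+\one_{\Omega_n}(\cA F+g_n).
\end{align*}
Note that these equations force $\ep_n=0$ outside $\Omega_n$.

The first three terms on the right are small linear operators applied to $(\ep_n)_n$. Indeed, recall that $|z_n|\gtrsim T$ outside $\Omega_n$. By \eqref{boundB}, the first has norm $O(T^{-1})$. By \eqref{boundB} and Lemma \ref{le:free} (i), the second has norm $O(T^{-1/4})$. By Lemma \ref{le:free} (ii), the third has norm $o(1)$. The last term is $O(\|(F,g)\|_T)$, by \eqref{AN} and \eqref{local}.

Proposition \ref{pr:model} and a Neumann series now give existence and uniqueness, with
\[
\Big\|\ep_n-\sum_j\alpha_{n,j}e^{-\lambda_{n,j}(s_n-T/\gamma_n)}Y_{n,j}\Big\|_{\cY_{T/\gamma_n}}\le C\|(F,g)\|_T+o(1)|\alpha| .
\]
This gives \eqref{lin2}. Together with \eqref{boundB} and \eqref{AN}, it also gives \eqref{lin1}. Applying these two estimates on each $D_{T+l}$ and using \eqref{discrete}, we obtain \eqref{lin3}.
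\end{proof}

\subsection{Nonlinear estimates}
Now $g$ and $F$ are given by \eqref{defg} and \eqref{defF}. In the next lemma $v$ may be any free wave of finite energy, and we put
\[
\omega(T)=\|v\|_{\cS_T}^{7/3}+\sum_n\|v\|_{\cY_{n,T}}.
\]
If $v$ is admissible, then $\omega(T)\lesssim T^{-a}$.

\begin{lemma}\label{le:nl}
For every $\eta>0$ there is a constant $C_\eta$, independent of $v$, such that if $T\ge C_\eta$, $\beta_0\le1/C_\eta$ and $\beta_1\le1$, then
\begin{equation}\label{nl}
\|(F,g)\|_T\le\eta\|\xi\|_T+C_\eta\Big(\|\xi\|_T^{\frac73}+\omega(T)+T^{-\frac52}+\beta_1T^{-\frac76}\Big).
\end{equation}
\end{lemma}
\begin{proof}
\emph{Terms quadratic in $b$.} By Lemma \ref{le:family},
\begin{equation}\label{quad}
|\partial_s^2c(b)-c'\cdot m|+\jb z^4|F_{n,2}|\lesssim|b||\ddot b|+|\dot b|^2 .
\end{equation}
By \eqref{GN}, the right side has $L^2(I_n)$ norm $O(\beta_0\|\xi\|_T)$. In particular, $\|\one_{\Omega_n}F_{n,2}\|_{\cN_T}\lesssim\beta_0\|\xi\|_T$.

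\emph{Far fields.} A direct computation gives, for $n'\ne n$,
\begin{equation}\label{far}
\big\|\one_{\Omega_n^c}|z_n|^{-2}\big\|_{\cS_T}\lesssim T^{-\frac12},\qquad\big\||z_n|^{-2}\big\|_{\cY_{n',T}}\lesssim T^{-\frac32}.
\end{equation}
Outside $\Omega_n$ we have $|P_n|\lesssim(T^{-1}+\beta_1)|z_n|^{-2}$. Using also \eqref{local}, \eqref{Theta} and \eqref{quad}, we find
\begin{align}
\|g_n\|_{\cY_{n,T}}&\lesssim\beta_0\|\xi\|_T+\omega(T)+T^{-\frac52}+\beta_1T^{-\frac32},\label{estg}\\
\|\ep_n\|_{\cY_{n,T}}&\lesssim\|\xi\|_T+\omega(T)+T^{-\frac52}+\beta_1T^{-\frac32},\label{epY}\\
\|\ep_n\|_{\cS_T}+\|\one_{\Omega_0}u\|_{\cS_T}&\lesssim\|\xi\|_T+\|v\|_{\cS_T}+T^{-\frac32}+\beta_1T^{-\frac12}.\label{epS}
\end{align}

\emph{Terms nonlinear in $u$.} By Young's inequality, for any $\eta'>0$,
\begin{equation}\label{young}
\begin{aligned}
|f'(q_b+\ep)-V|&\lesssim|b|\jb z^{-4}+\jb z^{-1}|\ep|+|\ep|^{\frac43}\\
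&\lesssim(|b|+\eta')\jb z^{-4}+C_{\eta'}|\ep|^{\frac43}.
\end{aligned}
\end{equation}
Hence
\[
\|\one_{\Omega_n}F_{n,1}\|_{\cN_T}\lesssim(\beta_0+\eta')\|\ep_n\|_{\cY_{n,T}}+C_{\eta'}\|\ep_n\|_{\cS_T}^{\frac73},\qquad\|\one_{\Omega_0}f(u)\|_{\cN_T}\le\|\one_{\Omega_0}u\|_{\cS_T}^{\frac73}.
\]

\emph{Cut-off errors.} By \eqref{BoxP} and \eqref{tail}, outside $\Omega_n$,
\[
|\Box P_n|\lesssim|z_n|^{-7}+\one_{\operatorname{supp}\chi_n}\Big((|\ddot b|+|\dot b|^2)|z_n|^{-4}+|\dot b|t^{-5}+|b|t^{-6}\Big).
\]
We estimate the term in $|z_n|^{-4}$ in $\jb{z_n}^{-3/4}L^2$, and the other terms in $L^1L^2$. This gives
\[
\|\one_{\Omega_n^c}\Box P_n\|_{\cN_T}\lesssim T^{-\frac34}\|\xi\|_T+\beta_1T^{-\frac32}+T^{-\frac52}.
\]
We add these bounds and choose $\eta'$ small in terms of $\eta$. Since $\beta_1^{7/3}\le\beta_1$, we obtain \eqref{nl}.
\end{proof}

From now on $v$ is admissible of order $a$, and we fix $a'\in(\frac32,a)$. If $\tn\xi_T<\infty$, we associate with $\xi$ the parameters
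\begin{equation}\label{bfromm}
b_n(s)=\int_s^\infty(s'-s)\,m_n(s')\,\dd s' .
\end{equation}
Summing over dyadic intervals and using $a>\frac32$, we have $|b_n(s)|+s|\dot b_n(s)|\lesssim s^{3/2}(T/s)^a\tn\xi_T$. Therefore
\begin{equation}\label{hardy}
\beta_0+T\beta_1+T^{\frac12}\|\dot b_n\|_{L^2(I_n)}\lesssim T^{\frac32}\tn\xi_T .
\end{equation}
In this way $(F,g)$ becomes a function of $\xi$ on the ball
\[
\mathbf B_T=\{\xi:\ \tn\xi_T\le T^{-a'}\}.
\]
The restriction to $D_{T+l}$ of an element of $\mathbf B_T$ lies in $\mathbf B_{T+l}$.

\begin{lemma}\label{le:lip}
We have $\tn{(F,g)(0)}_T\lesssim T^{-a}$. For $\xi,\bar\xi\in\mathbf B_T$,
\[
\tn{(F,g)(\xi)-(F,g)(\bar\xi)}_T\le o(1)\,\tn{\xi-\bar\xi}_T .
\]
\end{lemma}
\begin{proof}
The first claim follows from \eqref{nl}. For the second, by restriction to the sets $D_{T+l}$, it suffices to bound the difference in the norm $\|\cdot\|_T$. Let $\Lambda=\tn{\xi-\bar\xi}_T$ and $\sigma_T=T^{3/2-a'}=o(1)$. We denote by $\dd$ the derivative along the segment from $\bar\xi$ to $\xi$, which lies in $\mathbf B_T$. By \eqref{hardy}, \eqref{epY} and \eqref{epS}, along this segment,
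\begin{gather*}
\beta_0+T\beta_1+T^{\frac12}\|\dot b\|_{L^2}\lesssim\sigma_T,\qquad|\dd b|+T|\dd\dot b|\lesssim T^{\frac32}\Lambda,\\
\|\ep_n\|_{\cY_{n,T}}+\|\ep_n\|_{\cS_T}^{\frac73}+\|\one_{\Omega_0}u\|_{\cS_T}^{\frac73}\lesssim T^{-a'}.
\end{gather*}
We go through the terms of the previous proof.

\emph{Terms quadratic in $b$.} By Lemma \ref{le:family},
\begin{equation}\label{dquad}
|\dd(\partial_s^2c(b)-c'\cdot m)|+\jb z^4|\dd F_{n,2}|\lesssim|b||\dd\ddot b|+(|\ddot b|+|\dot b|^2)|\dd b|+|\dot b||\dd\dot b| .
\end{equation}
The right side has $L^2(I_n)$ norm $O(\sigma_T\Lambda)$.

\emph{Far fields.} By \eqref{Phi1} and \eqref{tail}, we have $|\dd P_n|\lesssim T^{1/2}\Lambda|z_n|^{-2}$ outside $\Omega_n$. With \eqref{far} and \eqref{Theta}, this yields
\begin{gather*}
\|\dd g_n\|_{\cY_{n,T}}\lesssim(T^{-1}+\sigma_T)\Lambda,\\
\|\dd\ep_n\|_{\cY_{n,T}}+\|\dd\ep_n\|_{\cS_T}+\|\one_{\Omega_0}\dd u\|_{\cS_T}\lesssim\Lambda .
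\end{gather*}

\emph{Terms nonlinear in $u$.} H\"older's inequality gives $\|\one_{\Omega_0}f'(u)\dd u\|_{L^1L^2}\le o(1)\Lambda$. Next,
\[
\dd F_{n,1}=(f'(q_b+\ep)-V)\,\dd\ep+(f'(q_b+\ep)-f'(q_b))\,\dd q_b .
\]
By \eqref{young}, the first term has $\cN_T$ norm at most
\[
C\big(\sigma_T+\eta'+C_{\eta'}\|\ep_n\|_{\cS_T}^{4/3}\big)\Lambda .
\]
This is $o(1)\Lambda$, since $\eta'$ is arbitrary. The second term is bounded pointwise by
\[
C\big(\jb z^{-1}|\ep|+|\ep|^{\frac43}\big)\jb z^{-3}|\dd b|\lesssim\big(\jb z^{-4}|\ep|+|\ep|^{\frac73}\big)T^{\frac32}\Lambda .
\]
So its $\cN_T$ norm is $O(\sigma_T\Lambda)$.

\emph{Cut-off errors.} Outside $\Omega_n$,
\[
|\dd\Box P_n|\lesssim\one_{\operatorname{supp}\chi_n}\Big(|\dd\ddot b||z_n|^{-4}+|\dd F_{n,2}|+T^{\frac12}\Lambda t^{-5}\Big).
\]
The $\cN_T$ norm of this term on $\Omega_n^c$ is $O(T^{-3/4}\Lambda)$. Integrating all these bounds along the segment completes the proof.
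\end{proof}

\section{Proof of Theorems \ref{thm1} and \ref{thm2}}\label{S4}
The first proposition turns convergence along one sequence of times into a rate of convergence.

\begin{proposition}[A priori decay]\label{pr:decay}
There is $\epsilon_0>0$ with the following property. Let $\bar b=(\bar b_n)$ be constant with $|\bar b|\le\epsilon_0$, and set $\bar Q_n=q_{n,\bar b_n}(z_n)$. Let $u$ be a solution of \eqref{wave} for large $t$ such that
\begin{equation}\label{hyp}
\limsup_{t\to+\infty}\Big\|\vec u-\vec v-\sum_n\vec Q_n\Big\|_\cH\le\epsilon_0,\qquad\liminf_{t\to+\infty}\Big\|\vec u-\vec v-\sum_n\vec{\bar Q}_n\Big\|_\cH=0 .
\end{equation}
Then, for large $T$, the function $u$ is given on $D_T$ by a solution $(\rho,b)$ of the modulated system. We have $b\to\bar b$ and $\dot b\to0$ at infinity. With constants depending on $u$, for large integers $T$ and large $t$,
\[
\|\xi\|_T+|\alpha(T)|\lesssim T^{-a},\qquad\Big\|\vec u(t)-\vec v(t)-\sum_n\vec{\bar Q}_n(t)\Big\|_\cH\lesssim t^{\frac32-a}.
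\]
\end{proposition}

The second proposition describes the solutions of the modulated system in $\mathbf B_T$. There, $b$ is always given by \eqref{bfromm}.

\begin{proposition}[Local parametrization]\label{pr:fix}
There are $c_0>0$ and an integer $T_0$ such that the following holds for $T\ge T_0$. For every $\alpha\in\R^J$ with $|\alpha|\le c_0T^{-a'}$, the modulated system has a unique solution $\xi^T(\alpha)\in\mathbf B_T$ with $\alpha(T)=\alpha$. It satisfies
\begin{equation}\label{lipalpha}
\tn{\xi^T(\alpha)-\xi^T(\bar\alpha)}_T\lesssim|\alpha-\bar\alpha| .
\end{equation}
Moreover, $\alpha(T+1)=\mathrm E\alpha+G_T(\alpha)$, where $|G_T(0)|\lesssim T^{-a}$ and the Lipschitz constant of $G_T$ is $o(1)$.
\end{proposition}

\subsection{Proof of the theorems from Propositions \ref{pr:decay} and \ref{pr:fix}}
\begin{proof}[Proof of Theorem \ref{thm1}]
In this proof $T$ is an integer.

\textbf{Step 1.} Construction of the family. Extend $G_T$ to $\R^J$ by composing it with the nearest point projection onto the ball $\{|\alpha|\le c_0T^{-a'}\}$. This does not increase its Lipschitz constant. Increasing $T_0$, we may assume that for $T\ge T_0$ the map $\mathrm E+G_T$ is a bi-Lipschitz bijection of $\R^J$, and a contraction with a fixed ratio $\theta<1$. For $A\in\R^J$, define
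\begin{equation}\label{orbit}
\alpha_{T_0}=A,\qquad\alpha_{T+1}=\mathrm E\alpha_T+G_T(\alpha_T).
\end{equation}
By \eqref{discrete}, $|\alpha_T|\lesssim(1+|A|)T^{-a}$. So, if $A$ lies in a bounded set $B$, there is $T_B$ such that $|\alpha_T|\le c_0T^{-a'}$ for all $T\ge T_B$.

By the uniqueness in Proposition \ref{pr:fix}, the solutions $\xi^T(\alpha_T)$, $T\ge T_B$, are restrictions of each other. Through \eqref{ansatz} they define one solution $u_A$ of \eqref{wave} on $(T_B^+,\infty)$.

Since $\tn\xi_{T_B}$ is finite, we have $\tn\xi_T\lesssim_AT^{-a}$. By Lemma \ref{le:lip} and \eqref{lin2}, the same bound holds for $\|(F,g)\|_T$ and $|\alpha(T)|$. We now use \eqref{lin1}, \eqref{hardy}, and \eqref{Pen} with $\bar b=0$, for $T$ comparable to $t$. This proves (i). In particular, $u_A\in\cM$.

\textbf{Step 2.} Surjectivity. Let $u\in\cM$, and apply Proposition \ref{pr:decay} with $\bar b=0$. Then $b$ is given by \eqref{bfromm}. Since $a>a'$, for $T$ large we have $\xi\in\mathbf B_T$ and $|\alpha(T)|\le c_0T^{-a'}$. Thus $\xi=\xi^T(\alpha(T))$, and $\alpha(T)$ satisfies the recursion in \eqref{orbit} for large $T$. The maps $\mathrm E+G_T$ are bijective, so this sequence extends backwards to $T_0$. If $A$ is its initial value, then $u=u_A$.

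\textbf{Step 3.} Distance between two solutions. Let $A,\bar A\in B$. We use bars for the objects attached to $\bar A$, and we set $d_T=\alpha_T-\bar\alpha_T$. We claim that, after increasing $T_B$, for all $T\ge T_B$,
\begin{align}
\|\vec u_A(t)-\vec u_{\bar A}(t)\|_\cH&\lesssim|d_T|&&\text{if }t>T^+,\label{upper}\\
\|\vec u_A(t)-\vec u_{\bar A}(t)\|_\cH&\gtrsim|d_T|&&\text{if }|t-T|\le1,\label{lower}
\end{align}
with constants independent of $T$.

Since $|d_{T+l}|\le\theta^l|d_T|$, estimate \eqref{lipalpha} gives $\|\xi-\bar\xi\|_{T+l}\lesssim\theta^l|d_T|$. By \eqref{bfromm},
\begin{equation}\label{db}
\|b_n-\bar b_n\|_{W^{1,\infty}(I_n)}\lesssim|d_T| .
\end{equation}
Then \eqref{Pen} and \eqref{dquad} bound the energy norm of $P_n[b]-P_n[\bar b]$ by $C|d_T|$. The same bound for $\rho-\bar\rho$ follows from \eqref{lin1} and Lemma \ref{le:lip}. This proves \eqref{upper}.

For \eqref{lower}, we write, on $\Omega_n$,
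\[
\ep_n-\bar\ep_n=(u_A-u_{\bar A})-(q_{n,b_n}-q_{n,\bar b_n}).
\]
Since $(\Psi_k,Z_j')=0$, we have, by \eqref{db},
\[
|(q_b-q_{\bar b},Z_j')|\lesssim(|b|+|\bar b|)|b-\bar b|\le o(1)|d_T| .
\]
The integrals \eqref{defalpha} that define $d_T$ involve only a region of bounded size on which $|t-T|\le C$. Hence
\[
|d_T|\lesssim\sup_{|t'-T|\le C}\|\vec u_A(t')-\vec u_{\bar A}(t')\|_\cH .
\]
Both solutions have uniformly bounded $\cS$ norms on this time interval. Subdividing it and using the Strichartz estimates, we bound the supremum by a constant times the value at any one time of the interval. This proves \eqref{lower}.

The map $A\mapsto\alpha_T$ is bi-Lipschitz for each $T$. So \eqref{upper} and \eqref{lower} give (ii), as well as the injectivity of $A\mapsto u_A$.

\textbf{Step 4.} Exponential rates. If $A\ne\bar A$, then $d_T\ne0$ for all $T$, and $d_{T+1}=(\mathrm E+B_T)d_T$ for some matrices $B_T\to0$. By the Perron-type theorem of \cite[Theorem 1]{Pi}, for any such sequence, $|d_T|^{1/T}$ converges to the modulus of an eigenvalue of $\mathrm E$. This limit is $e^{-\nu}$, with $\nu$ one of the $\nu_{n,j}$. By \eqref{upper} and \eqref{lower}, every limit point as $t\to+\infty$ of
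\[
t^{-1}\log\|\vec u_A(t)-\vec u_{\bar A}(t)\|_\cH
\]
lies in $[-\nu,-(1-C_0\delta)\nu]$. The set $\cM$ does not depend on $\delta$, so this conclusion holds for the same two solutions and for every small $\delta$, with $\nu$ in a fixed finite set. Letting $\delta\to0$ gives (iii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
By Lemma \ref{le:family}, we can write $\theta_n(t)q_n=q_{n,\bar b_n(t)}$. If $\mathcal O$ is small, then $|\bar b(t)|\le\epsilon_0$ and the first condition in \eqref{hyp} holds. The second holds when $\bar b$ is any limit point of $\bar b(t)$ as $t\to+\infty$. Proposition \ref{pr:decay} gives the convergence. The states $q_{n,\bar b_n}$ are non-degenerate by conformal invariance, so Theorem \ref{thm1} applies to them.
\end{proof}

\subsection{Proof of Proposition \ref{pr:decay}}
We do not know in advance that the space-time norms of $u$ are finite. We therefore estimate truncated functions first.

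\textbf{Step 1.} Truncation. Choose times $t_i\to\infty$ that realize the lower limit in \eqref{hyp}. Let $v^i$ be the free wave that has the same Cauchy data as $u-v-\sum\bar Q_n$ at time $t_i$. Its energy tends to $0$. Define
\[
u^i=u\quad\text{for }t\le t_i,\qquad u^i=\sum_n\bar Q_n+v+v^i\quad\text{for }t\ge t_i .
\]
Then $\vec u^{\,i}$ is continuous in $\cH$, and $\Box u^i=f(u^i)+\mathcal E^i$, where
\[
\mathcal E^i=\one_{t>t_i}\Big(\sum_nf(\bar Q_n)-f(u^i)\Big).
\]
For $t>t_i$, we have
\[
|\mathcal E^i|\lesssim\sum_{n\ne n'}\jb{z_n}^{-4}\jb{z_{n'}}^{-3}+\sum_n\jb{z_n}^{-4}|v+v^i|+|v+v^i|^{\frac73}.
\]
The first sum is $O(t^{-3})$ in $L^2_x$, and $v+v^i$ tends to $0$ in $\cX(t>t_i)$. Hence, for any fixed large $T_1$,
\[
e_i:=\|\mathcal E^i\|_{\cN_{T_1}}+\|\vec v^{\,i}\|_\cH\longrightarrow0 .
\]

Define the parameters by the explicit formula
\[
b_n^i=\cF\big[(u^i-Q_n,Z_n)\big],
\]
where the scalar product is taken in $z_n$ at fixed $s_n$. Let $\ep_n^i$, $\rho^i$ and $m^i$ be given by \eqref{ansatz}, with $u^i$ and $v+v^i$ in place of $u$ and $v$.

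By \eqref{hyp}, there is an integer $T_1$ such that, for large $i$, the function $u^i-v-\sum Q_n$ has energy norm $O(\epsilon_0)$ for all $t\ge T_1/2$. Near the $n$-th soliton, $v$ and the other solitons are small in $L^2$ on regions of bounded size. So, after increasing $T_1$,
\begin{equation}\label{small}
\beta_0^i(T)+\beta_1^i(T)+|\alpha^i(T)|\lesssim\epsilon_0\qquad\text{for }T\ge T_1\text{ and }i\text{ large}.
\end{equation}

For $t>t_i$ we have $u^i-\bar Q_n=v+v^i+\sum_{n'\ne n}\bar Q_{n'}$. By \eqref{local} and Lemma \ref{le:family} (i), the function $(u^i-Q_n,Z_n)-\bar b_n$ is square integrable. Hence $b_n^i-\bar b_n\in H^2$. It follows from \eqref{BoxP} that
\[
\Box\rho^i=\one_{t\le t_i}f(u)+\one_{t>t_i}\sum_nf(\bar Q_n)-\sum_n\Box P_n[b^i]\in\cN_{T_1}.
\]
For $t>t_i$ we also have $\rho^i=\sum_n(\bar Q_n-P_n[b^i])$, which tends to $0$ in energy as $t\to\infty$ by Lemma \ref{le:P} (ii). By \eqref{duhamel}, $\rho^i=\cA\Box\rho^i\in\cX_{T_1}$.

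Finally, $(\ep_n^i,Z_n)=(u^i-Q_n,Z_n)-b_n^i$ by Lemma \ref{le:family} (i). So \eqref{filter} gives $m^i_n=\cK(\ep_n^i,Z_n)$. We conclude that $\xi^i=(\rho^i,m^i)$ has finite norm and solves \eqref{L} with the data $(F^i+\mathcal E^i,g^i)$. Here $F^i$ and $g^i$ are computed with the free wave $v+v^i$.

\textbf{Step 2.} Uniform estimates. We omit the index $i$ except in $e_i$, and we set
\[
X(T)=\|\xi\|_T,\qquad \mathcal D(T)=\|(F+\mathcal E,g)\|_T,\qquad R(T)=T^{-a}+\beta_1(T)T^{-\frac76}+e_i .
\]
Let $\eta>0$ be small, depending only on the constants of Proposition \ref{pr:lin}. We then take $\epsilon_0$ small and $T_1$ large in terms of $\eta$. By \eqref{lin1}, \eqref{small} and Lemma \ref{le:nl}, for $T\ge T_1$,
\begin{equation}\label{XD}
X\le C(|\alpha|+\mathcal D),\qquad \mathcal D\le\eta X+C_\eta X^{\frac73}+CC_\eta R .
\end{equation}
Hence $X\le C_\eta'(|\alpha|+R+X^{7/3})$. The function $X$ is continuous and tends to $0$ as $T\to\infty$, while $|\alpha|+R$ is uniformly small for $T\geq T_1$ and $i$ large. By a continuity argument, $X$ is so small on $[T_1,\infty)$ that $C_\eta X^{4/3}\le\eta$.

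Then \eqref{XD} gives $\mathcal D\le C\eta|\alpha|+C''_\eta R$, with $C$ independent of $\eta$. We insert this in \eqref{lin1} and \eqref{lin2}. For some $\theta<1$, we obtain
\begin{equation}\label{key}
\begin{gathered}
X(T)+\sup_{t>T^+}\|\vec\rho(t)\|_\cH\lesssim|\alpha(T)|+R(T),\\
|\alpha(T+1)|\le\theta|\alpha(T)|+CR(T).
\end{gathered}
\end{equation}
Since $R(T)\lesssim T^{-7/6}+e_i$, estimate \eqref{discrete} yields, uniformly in $i$,
\begin{equation}\label{unif}
\|\xi^i\|_T+\sup_{t>T^+}\|\vec\rho^{\,i}(t)\|_\cH\lesssim T^{-\frac76}+e_i .
\end{equation}

\textbf{Step 3.} Passage to the limit. Let $b_n=\cF[(u-Q_n,Z_n)]$, and let $\rho$ be given by \eqref{ansatz}. On any bounded set, $u^i=u$ for large $i$, and the kernel of $\cF$ decays exponentially. So $b^i\to b$ in $H^2_{\rm loc}$, and $\rho^i\to\rho$ in $L^2_{\rm loc}$. By lower semicontinuity, \eqref{unif} holds for $\xi=(\rho,\ddot b)$ with $e_i$ replaced by $0$.

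By Lemma \ref{le:nl} and \eqref{epY}, $\Box\rho\in\cN_{T_1}$. Then \eqref{duhamel} and \eqref{filter} show that $(\rho,b)$ solves the modulated system. The argument of Step 2 now gives \eqref{key} for this solution, with $R(T)=T^{-a}+\beta_1(T)T^{-7/6}$.

\textbf{Step 4.} Improvement of the rate. Suppose that $\|\xi\|_T\lesssim T^{-\sigma}$ with $\sigma\ge\frac76$. Then $\ddot b$ is integrable, so $\dot b$ has a limit at infinity. This limit is $0$ because $b$ is bounded. Summing over dyadic intervals, we get $\beta_1(T)\lesssim T^{1/2-\sigma}$. By \eqref{key} and \eqref{discrete},
\[
\|\xi\|_T+|\alpha(T)|+\sup_{t>T^+}\|\vec\rho(t)\|_\cH\lesssim T^{-\min(a,\,\sigma+\frac23)}.
\]
We start from $\sigma=\frac76$. Since $\frac76+\frac43=\frac52\ge a$, two iterations give the rate $T^{-a}$.

Consequently $\beta_1(T)\lesssim T^{1/2-a}$. As $a>\frac32$, the function $b$ has a limit $b^\infty$, and $|b(s)-b^\infty|\lesssim s^{3/2-a}$. By Lemma \ref{le:P} (ii), the energy norm of
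\[
u-v-\sum_nq_{n,b_n^\infty}(z_n)
\]
at time $t$ is $O(t^{3/2-a})$. Since the solitons separate, the second condition in \eqref{hyp} forces $q_{n,b_n^\infty}=q_{n,\bar b_n}$ for every $n$. Thus $b^\infty=\bar b$, and the proof is complete. \qed

\subsection{Proof of Proposition \ref{pr:fix}}
For $\xi\in\mathbf B_T$, let $\mathcal T_\alpha\xi$ be the solution of \eqref{L} with the data $(F,g)(\xi)$ and with $\alpha(T)=\alpha$. By \eqref{lin3} and Lemma \ref{le:lip},
\begin{gather*}
\tn{\mathcal T_\alpha\xi}_T\le C(|\alpha|+T^{-a})+o(1)\tn\xi_T,\\
\tn{\mathcal T_\alpha\xi-\mathcal T_{\bar\alpha}\bar\xi}_T\le C|\alpha-\bar\alpha|+o(1)\tn{\xi-\bar\xi}_T .
\end{gather*}
Take $c_0=1/(2C)$ and $T_0$ large. Since $a>a'$, the map $\mathcal T_\alpha$ is a contraction of $\mathbf B_T$ whenever $|\alpha|\le c_0T^{-a'}$. Its fixed points are exactly the solutions of the modulated system in $\mathbf B_T$ with $\alpha(T)=\alpha$. This gives existence, uniqueness and \eqref{lipalpha}, and also $\tn{\xi^T(0)}_T\lesssim T^{-a}$.

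By Lemma \ref{le:lip}, the data of $\xi^T(0)$ have norm $O(T^{-a})$. The data of $\xi^T(\alpha)$ and of $\xi^T(\bar\alpha)$ differ by $o(1)|\alpha-\bar\alpha|$. Applying \eqref{lin2} to $\xi^T(0)$ and to $\xi^T(\alpha)-\xi^T(\bar\alpha)$, we obtain the two properties of $G_T$. \qed

\begin{thebibliography}{99}
\bibitem{Ag} S. Agmon, Spectral properties of Schr\"odinger operators and scattering theory, \emph{Ann. Scuola Norm. Sup. Pisa} 2 (1975), 151--218.
\bibitem{Ch} G. Chen, Multisolitons for the defocusing energy critical wave equation with potentials, arXiv:1705.03120.
\bibitem{CJ} G. Chen and J. Jendrej, Asymptotic stability and classification of multi-solitons for Klein--Gordon equations, arXiv:2301.10279.
\bibitem{CHS} X. Chen, J. Holmer and S. Shen, Radiation and persistent shape dynamics for the five-dimensional energy-critical nonlinear wave equation, arXiv:2611.17243.
\bibitem{Co} V. Combet, Multi-soliton solutions for the supercritical gKdV equations, \emph{Comm. Partial Differential Equations} 36 (2011), 380--419.
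\bibitem{CF} R. C\^ote and X. Friederich, On smoothness and uniqueness of multi-solitons of the non-linear Schr\"odinger equations, \emph{Comm. Partial Differential Equations} 46 (2021), 2325--2385.
\bibitem{Ding} W. Ding, On a conformally invariant elliptic equation on $\R^n$, \emph{Comm. Math. Phys.} 107 (1986), 331--335.
\bibitem{DJKM} T. Duyckaerts, H. Jia, C. Kenig and F. Merle, Soliton resolution along a sequence of times for the focusing energy critical wave equation, \emph{Geom. Funct. Anal.} 27 (2017), 798--862.
\bibitem{DKM} T. Duyckaerts, C. Kenig and F. Merle, Solutions of the focusing nonradial critical wave equation with the compactness property, \emph{Ann. Sc. Norm. Super. Pisa Cl. Sci.} 15 (2016), 731--808.
\bibitem{DM} T. Duyckaerts and F. Merle, Dynamics of threshold solutions for energy-critical wave equation, \emph{Int. Math. Res. Pap.} (2008), rpn002.
\bibitem{Kad} I. Kadar, Construction of multi-soliton solutions for the energy critical wave equation in dimension 3, arXiv:2409.05267.
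\bibitem{Ka} T. Kato, Growth properties of solutions of the reduced wave equation with a variable coefficient, \emph{Comm. Pure Appl. Math.} 12 (1959), 403--425.
\bibitem{KT} M. Keel and T. Tao, Endpoint Strichartz estimates, \emph{Amer. J. Math.} 120 (1998), 955--980.
\bibitem{KM} C. Kenig and F. Merle, Global well-posedness, scattering and blow-up for the energy-critical focusing non-linear wave equation, \emph{Acta Math.} 201 (2008), 147--212.
\bibitem{Ma} Y. Martel, Asymptotic $N$-soliton-like solutions of the subcritical and critical generalized Korteweg--de Vries equations, \emph{Amer. J. Math.} 127 (2005), 1103--1140.
\bibitem{MM1} Y. Martel and F. Merle, Construction of multi-solitons for the energy-critical wave equation in dimension 5, \emph{Arch. Ration. Mech. Anal.} 222 (2016), 1113--1160.
\bibitem{MM2} Y. Martel and F. Merle, Existence of multi-solitons with any parameters for the 5D energy critical wave equation, arXiv:2510.19609.
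\bibitem{MM3} Y. Martel and F. Merle, Classification of multi-solitons in one sense of time for the 5D energy-critical wave equation, arXiv:2609.09967.
\bibitem{MS} V. Maz'ya and T. Shaposhnikova, On pointwise interpolation inequalities for derivatives, \emph{Math. Bohem.} 124 (1999), 131--148.
\bibitem{MW} M. Musso and J. Wei, Nondegeneracy of nodal solutions to the critical Yamabe problem, \emph{Comm. Math. Phys.} 340 (2015), 1049--1107.
\bibitem{Pi} M. Pituk, More on Poincar\'e's and Perron's theorems for difference equations, \emph{J. Difference Equ. Appl.} 8 (2002), 201--216.
\bibitem{RSS} I. Rodnianski, W. Schlag and A. Soffer, Dispersive analysis of charge transfer models, \emph{Comm. Pure Appl. Math.} 58 (2005), 149--216.
\bibitem{SS} H. Smith and C. Sogge, Global Strichartz estimates for nontrapping perturbations of the Laplacian, \emph{Comm. Partial Differential Equations} 25 (2000), 2171--2183.
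\bibitem{St} R. Strichartz, Convolutions with kernels having singularities on a sphere, \emph{Trans. Amer. Math. Soc.} 148 (1970), 461--471.
\bibitem{Tr} N. Trudinger, Remarks concerning the conformal deformation of Riemannian structures on compact manifolds, \emph{Ann. Scuola Norm. Sup. Pisa} 22 (1968), 265--274.
\bibitem{Y1} X. Yuan, On multi-solitons for the energy-critical wave equation in dimension 5, arXiv:1809.05414.
\bibitem{Y2} X. Yuan, Construction of excited multi-solitons for the 5D energy-critical wave equation, arXiv:2005.11496.
\bibitem{Y3} X. Yuan, Construction of excited multi-solitons for the focusing 4D cubic wave equation, arXiv:2103.04168.
\end{thebibliography}

\end{document}
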